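# Independence of consecutive separatrix crossings and ergodicity of adiabatic chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a slowly perturbed one-frequency system crosses a separatrix, the outcome is random in the limit ε → 0. Neishtadt asked when the outcomes of consecutive crossings are independent, and conjectured that they typically are. We prove this conjecture, with an explicit criterion, for general perturbations and any number of crossings. For analytic, slowly periodic double-well Hamiltonians, independence can fail only if the areas of the two wells differ by a constant. We then pass to infinite time. For a generic such Hamiltonian whose two areas trace a simple closed curve, the time averages of most true orbits in the zone swept by the separatrix converge, as ε → 0, to the uniform average over that zone.

## 1. The problem and the results

### 1.1 Setting

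Consider
$$\dot q=E_p+\varepsilon f_1,\qquad \dot p=-E_q+\varepsilon f_2,\qquad \dot z=\varepsilon g. \tag{1}$$
Here $z$ ranges over an open subset of $\mathbb R^d$, $d\ge1$; some coordinates may be angles. The function $E(p,q,z)$ and the functions $f_1,f_2,g$ of $(p,q,z,\varepsilon)$ are $C^\infty$.

For each $z$, the Hamiltonian $E$ has a saddle $C(z)$ with eigenvalues $\pm\lambda(z)$, $\lambda>0$. Its two homoclinic loops $l_1,l_2$ form a figure eight on which $E=0$. They bound three annuli of periodic orbits: $G_1,G_2$ inside the loops, where $E<0$, and $G_3$ outside, where $E>0$.

A periodic orbit is labelled by its *sheet* $\nu\in\{1,2,3\}$ and by $w=(h,z)$, where $h=E$. The *slow space* consists of the three sheets glued along $h=0$. Let $W_\varepsilon(\tau)$ be the projection to this space of a solution of (1) at time $t=\tau/\varepsilon$.

In the following definitions, set $\varepsilon=0$ in $f_1,f_2,g$. Put $\chi=E_qf_1+E_pf_2+E_zg$, and let $T$ be the period. The averaged system is
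$$\frac{dw}{ds}=Y_\nu(w):=\Big(\oint\chi\,dt,\ \oint g\,dt\Big),\qquad d\tau=T\,ds .$$
Thus $s/\varepsilon$ counts turns. Define
$$\Theta_i=-\oint_{l_i}\chi\,dt\quad(i=1,2),\qquad \Theta_3=\Theta_1+\Theta_2,\qquad v(z)=g(C(z),z,0),$$
$$(\phi_1,\phi_2,\phi_3)=(\Theta_1,\Theta_2,-\Theta_3),\qquad P_\nu=\frac{\phi_\nu^+}{\phi_1^++\phi_2^++\phi_3^+},$$
where $\phi^\pm=\max(\pm\phi,0)$. The number $\phi_\nu$ is the flux from the separatrix into sheet $\nu$.

The *limit process* $W$ follows the averaged system. Whenever it reaches a point $(0,z)$, it continues on sheet $\nu$ with probability $P_\nu(z)$, independently of the past.

### 1.2 What was known

For **one** crossing, Neishtadt [1] proved the formula for $P_\nu$ with random initial data, together with sharp error estimates for averaging. Neishtadt and Okunev [2] proved the formula under Anosov's definition of probability, in which $\varepsilon$ is random. Markov limits are also known when vanishing noise is added to the equations [12, 13].

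For **several** crossings without noise, there are asymptotic formulas for the jump of the slow variables [3–6] and for the phase between crossings [2, 7]. Independence is commonly assumed on the heuristic ground that the jump stretches the phase; see [14, §6.4.7]. In [1, §2.4, Remark 7], Neishtadt calls it an important open question when independence holds, and proposes that it holds typically.

It can fail. Cary and Skodje [7] found correlations when $\Theta_1\equiv\Theta_2$. For Hamiltonian systems with wells of equal area, there are stability islands of total measure bounded below as $\varepsilon\to0$, in which the same well is chosen forever [8, 9].

For slowly periodic Hamiltonians, the period map of the limit process is a *polymorphism* in the sense of Neishtadt and Treschev [10]. They studied its ergodic properties, and Golubtsov [11] gave piecewise linear ergodic examples. I know of no earlier proof that iterates of this model describe the differential equation, or of a generic ergodicity theorem for it.

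### 1.3 Independence

A *transversal trajectory* is a continuous curve $W:[0,R]\to$ slow space with the following properties.

- It meets $h=0$ only at times $0<\tau_1<\dots<\tau_N<R$, at points $z_1,\dots,z_N$.
- Its successive arcs solve the averaged system on sheets $\nu_0,\dots,\nu_N$.
- At each crossing, $\phi_{\nu_{k-1}}(z_k)<0<\phi_{\nu_k}(z_k)$.

Let $\Phi_0$ be the $s$-length of the first arc, as a function of the initial point. For $1\le k<N$ and $z$ near $z_k$, let $\Phi_k(z)$ be the $s$-length of the arc that leaves $(0,z)$ on sheet $\nu_k$. These functions are $C^1$ (§3). The trajectory is *nondegenerate* if
$$\Theta_1(z_k)\ne\Theta_2(z_k)\quad\text{and}\quad v(z_k)\cdot\nabla\Phi_k(z_k)\neq0\qquad(1\le k<N). \tag{2}$$

**Theorem 1.**

(a) *Let $W$ be a nondegenerate transversal trajectory with $N\ge1$. Let $X(u)$ be a $C^1$ curve of initial points such that $X(0)$ projects to $W(0)$ and $\frac{d}{du}\Phi_0(X(u))\ne0$ at $u=0$. Let $u$ be uniform on an interval $I_\varepsilon$ that shrinks to $0$, with $|I_\varepsilon|/\varepsilon\to\infty$. Then, for every small $r>0$,*
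$$\lim_{\varepsilon\to0}\mathbb P\Big(\sup_{[0,R]}\operatorname{dist}(W_\varepsilon,W)<r\Big)=\prod_{k=1}^NP_{\nu_k}(z_k).$$

(b) *Let the initial point $X$ have a density on an affine subspace $\Pi$ of phase space. Suppose that almost surely the limit process is a nondegenerate transversal trajectory on $[0,R]$, with $d(\Phi_0|_\Pi)(X)\neq0$ if it has a crossing. Then $(X,W_\varepsilon)$ converges in law to $(X,W)$, in the uniform topology on paths.*

The condition on $\Phi_0$ is automatic when $\Pi$ is the whole space, because $Y_{\nu_0}\cdot\nabla\Phi_0=-1$.

Anosov's definition is also covered. Write $\varepsilon=\mu\varepsilon_0$ and treat $\mu$ as a constant slow variable. Each $\Phi_k$ becomes $\Phi_k/\mu$, so (a) applies to the curve on which only $\mu$ varies.

A *periodic double well* is a real-analytic function $H(p,q,z)$, $z\in\mathbb T=\mathbb R/\mathbb Z$, with two properties. It tends to $+\infty$ uniformly as $|p|+|q|\to\infty$. For each $z$ it has exactly three critical points, all nondegenerate: a saddle and two continuously labelled minima.

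Hamilton's equations with $\dot z=\varepsilon$ have the form (1), with $E=H-H(C(z),z)$ and $v=1$. Let $S_1(z),S_2(z)$ be the areas inside the loops, and put $S_3=S_1+S_2$. Let $J(h,z)$ be the area enclosed by a periodic orbit. The standard identities [1, §2.3] are
$$\partial_hJ=T,\qquad \partial_zJ=-\oint\chi\,dt,\qquad\Theta_\nu=S_\nu'.$$
In particular, $J$ is constant along averaged arcs.

**Theorem 2.**

(a) *Fix $E$. For a residual set of $(f_1,f_2,g)$ in the weak $C^\infty$ topology, every transversal trajectory from almost every initial point is nondegenerate.*

(b) *Let $H$ be any periodic double well for which $S_1-S_2$ is not constant. Let the initial point have a density, either in $(p,q,z)$ or in $(p,q)$ with $z$ fixed. Then the hypotheses of Theorem 1(b) hold for every $R$. Hence $W_\varepsilon$ converges in law to the limit process.*

Theorems 1 and 2(a) prove Neishtadt's conjecture. By Theorem 2(b), the Cary–Skodje case $\Theta_1\equiv\Theta_2$ is the only exception among periodic double wells.

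### 1.4 Infinite time

Let $H$ be a periodic double well. The *swept zone* $\Omega\subset\mathbb R^2\times\mathbb T$ consists of the separatrices, the points of $G_\nu$ with $J>\min S_\nu$ for $\nu=1,2$, and the points of $G_3$ with $J<\max S_3$.

Let $J$ be a regular value attained by $S_\nu$. An *excursion* is a component of $\{S_\nu>J\}\subset\mathbb T$ if $\nu=1,2$, or of $\{S_3<J\}$ if $\nu=3$. Let $\sigma_\nu$ exchange the two ends of every excursion on sheet $\nu$. If $S_\nu$ is not constant, $\sigma_\nu$ is a smooth involution of $\mathbb T\setminus Z_\nu$, where $Z_\nu$ is the finite set on which $S_\nu$ takes a critical value.

Call $H$ *irreducible* if none of $S_1,S_2,S_3,S_1-S_2$ is constant, and every measurable subset of $\mathbb T$ invariant under $\sigma_1,\sigma_2,\sigma_3$ has measure $0$ or $1$.

**Theorem 3.** *Let $H$ be irreducible, and let $X(t)$ denote the true solution. Let $a$ be a continuous function on $\mathbb R^2\times\mathbb T$, with mean $\langle a\rangle$ over $\Omega$. Then*
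$$\lim_{\varepsilon\to0,\ R\to\infty}\ \int_\Omega\Big|\frac\varepsilon R\int_0^{R/\varepsilon}a(X(t))\,dt-\langle a\rangle\Big|\,dX(0)=0 .$$
*No relation between $\varepsilon$ and $R$ is required, and the Birkhoff average $R=\infty$ is allowed.*

Thus, for each $r>0$, all orbits from $\Omega$ outside a set of measure $o(1)$ are $r$-dense in $\Omega$. Islands of perpetual adiabatic invariance have vanishing total measure, in contrast with [8, 9].

**Example.** Take $H=p^2/2+q^4/4+\alpha q^3/3-\beta q^2/2$ with $\beta>0$. Both areas increase with $\beta$, and their $\alpha$-derivatives have opposite signs. So $(\alpha,\beta)\mapsto(S_1,S_2)$ is a local analytic diffeomorphism. For small $r$ we can therefore choose analytic $\alpha(z),\beta(z)$ with
$$S_1=S_0+r\cos2\pi z,\qquad S_2=S_0+r\cos2\pi(z-\theta).$$
Then $\sigma_2\sigma_1$ is rotation by $2\theta$, and $H$ is irreducible if $\theta$ is irrational.

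Irreducibility has one obvious obstruction. A *barrier* is a pair $z\ne z'$ with $\sigma_1z=\sigma_2z=\sigma_3z=z'$. Excursions on one sheet are nested or disjoint, so both arcs bounded by a barrier are invariant.

Let $\mathcal B$ be the Banach space of real functions on $\mathbb R^2\times\mathbb T$ with bounded holomorphic extension to a fixed complex strip. Let $\mathcal U$ be an open subset of an affine space $H_0+\mathcal B$ that consists of periodic double wells. A small ball around the example is such a set.

**Theorem 4.** *For $H$ in a residual subset of $\mathcal U$, $H$ is irreducible if and only if it has no barrier. In particular, Theorem 3 applies to a generic $H$ for which $z\mapsto(S_1(z),S_2(z))$ is a simple closed curve.*

All these results concern the limit $\varepsilon\to0$. Ergodicity for a fixed $\varepsilon$ is not claimed.

**Method.** We show that a crossing acts on tangent vectors as a shear of size $|\ln\varepsilon|$. This is a differential form of the leading term in the jump formulas [3, 5, 6], but we derive it directly. We then push forward short curves, in the spirit of standard pairs [15].

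## 2. One passage by the saddle

Write $L=|\ln\varepsilon|$, $\ell=1+|\ln|h||$ and $b=v/\lambda$. All estimates are uniform for $z$ in a compact set.

Tangent vectors to a sheet are written $\eta=(\eta^h,\eta^z)$. Let $\mathcal N$ be the space of linear maps $\eta\mapsto(0,\eta^hc)$, $c\in\mathbb R^d$. The product of two such maps is zero. Hence matrices in $\mathrm{Id}+\mathcal N$ multiply by adding their $\mathcal N$-parts. They preserve $\eta^h$, and they fix every vector with $\eta^h=0$. We write $O_{\mathcal N}$ for an error that lies in $\mathcal N$, and we put
$$B(z)\eta=(0,\eta^hb(z)).$$

By the Morse lemma with parameters, there are coordinates $x,y$ in a box $|x|,|y|\le\rho$ around the saddle such that $E=xy$ and $y$ is the unstable direction. By Fenichel's theorem [16], the hypersurfaces $x=0$ and $y=0$ persist as locally invariant hypersurfaces. They are of any prescribed finite smoothness, also in $\varepsilon$.

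Straighten them by an $O(\varepsilon)$ change of $(p,q)$ supported near the saddle. The system keeps the form (1). The function $\chi$ changes by a time derivative along the unperturbed flow, so $Y_\nu$, $\Theta_\nu$ and $v$ are unchanged. In the box we now have
$$\dot x=-x(\tilde\lambda+\varepsilon\alpha),\qquad\dot y=y(\tilde\lambda+\varepsilon\beta),\qquad\dot h=\varepsilon h(\beta-\alpha),$$
with smooth coefficients, $\tilde\lambda>0$ and $\tilde\lambda(0,0,z)=\lambda(z)$.

Let $\Sigma_i$ be the side $x=\pm\rho$ through which $l_i$ enters the box. Extend it to a transversal section meeting each relevant periodic orbit of $G_i\cup G_3$ once. Use $w=(h,z)$ as coordinates on it, and put $\Sigma_3=\Sigma_1$.

A *step* is the passage to the next hit of $\Sigma_1\cup\Sigma_2$. A *turn* on sheet $\nu$ is a return to $\Sigma_\nu$. It consists of $m_\nu$ steps, where $m_1=m_2=1$ and $m_3=2$.

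**Lemma 1.** *Fix $c>0$. Let $w\in\Sigma_i$, with $|h|$ small and $|h|\ge c\varepsilon$. The step from $w$ takes time $O(\ell)$. It ends on $\Sigma_j$, where $j=i$ if $h<0$ and $j=3-i$ if $h>0$. It has the form*
$$w\mapsto w+\varepsilon\tilde Y(w)+r,\qquad r=O(\varepsilon^2\ell^2),\quad Dr=O(\varepsilon^2\ell^2/|h|), \tag{3}$$
*where*
$$\tilde Y^h=-\Theta_j(z)+O(|h|\ell),\qquad|\tilde Y|+|\partial_z\tilde Y|=O(\ell),\qquad D\tilde Y=-B(z)/h+O(\ell).$$

*Proof.* The sign of $h$ is constant in the box, which gives the rule for $j$. Use $U=(\ln|h|,z)$ as the unknown and $\theta=\ln|y|$ as time. Then
$$\frac{dU}{d\theta}=\varepsilon F,\qquad F=\frac{(\beta-\alpha,\ g)}{\tilde\lambda+\varepsilon\beta}.$$
Differentiation in $\ln|h|$ acts on $F$ as $x\partial_x$, and differentiation in $\theta$ acts as $y\partial_y-x\partial_x$. So the first and second derivatives of $F$ in $(U,\theta,\varepsilon)$ are bounded.

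The variable $\theta$ runs from $\ln(|h|/\rho)$ to $\ln\rho$, an interval of length $O(\ell)$, and $\varepsilon\ell\to0$. Gronwall's inequality gives $U=U_0+O(\varepsilon\ell)$ and $\partial U/\partial U_0=\mathrm{Id}+O(\varepsilon\ell)$. The second estimate includes the dependence of the initial $\theta$ on $U_0$. Substituting into the integral equation gives the exit value
$$U_0+\varepsilon\mathcal F(U_0)+O(\varepsilon^2\ell^2),$$
with the same bound for the $U_0$-derivative of the remainder. Here $\mathcal F=\int F\,d\theta$ is taken at $\varepsilon=0$ along the arc $xy=h$.

Suppressing $z$, write $F|_{\varepsilon=0}=F_0+F_1(x)+F_2(y)+xyF_3(x,y)$ with $F_1(0)=F_2(0)=0$. Then
$$\mathcal F=F_0\ln\frac{\rho^2}{|h|}+\int_{|h|/\rho}^{\rho}\big(F_1(\pm t)+F_2(\pm t)\big)\frac{dt}t+h\int F_3\,d\theta .$$
Hence $|\mathcal F|+|\partial_z\mathcal F|=O(\ell)$ and $h\,\partial_h\mathcal F=-F_0+O(|h|\ell)$. The $z$-part of $F_0$ is $b$.

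Now exponentiate the first coordinate. The passage through the box takes the form (3), with first-order term $(h\mathcal F^1,\mathcal F^z)$. This term has $h$-component $O(|h|\ell)$ and derivative $-B/h+O(\ell)$.

The rest of the step follows $l_j$ for a bounded time. It is smooth in $(w,\varepsilon)$ and is the identity at $\varepsilon=0$. At $h=0$, the $h$-component of its first-order term is $-\Theta_j$, because $\chi$ vanishes on the separatrices inside the box. Composing the two maps proves the lemma. ∎

For fixed $h\neq0$, the first-order term of a full turn is $Y_\nu$. Therefore
$$Y_\nu^h=-\Theta_\nu+O(|h|\ell),\qquad T+|Y_\nu|+|\partial_zY_\nu|=O(\ell),\qquad DY_\nu=-m_\nu B/h+O(\ell). \tag{4}$$

## 3. Between two crossings

### 3.1 The averaged arc

Near a point $(0,z_*)$ with $\Theta_\nu(z_*)\ne0$, use $h$ as time:
$$\frac{dz}{dh}=\frac{Y^z_\nu}{Y^h_\nu},\qquad\frac{ds}{dh}=\frac1{Y^h_\nu}. \tag{5}$$
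By (4), the right sides and their $z$-derivatives are $O(\ell)$, which is integrable in $h$. So there is a unique solution through $(0,z_*)$. It is $C^1$ in $z_*$, and the transition map from $h=0$ to a nearby level is a local diffeomorphism. Consequently each $\Phi_k$ is $C^1$, the map $W(0)\mapsto z_1$ is a submersion, and $z_k\mapsto z_{k+1}$ is a local diffeomorphism.

Near such points define
$$\kappa_\nu=m_\nu/\Theta_\nu,\qquad K_\nu(w)=\mathrm{Id}-\kappa_\nu(z)\ln|h|\,B(z).$$
If $V$ is a tangent vector at $w$, call $\eta=K_\nu(w)V$ the *corrected vector*. It has the same $h$-component as $V$.

By (4), $dK_\nu/ds=m_\nu B/h+O(\ell^2)$. This cancels the singular term in the variational equation $dV/ds=DY_\nu V$, leaving
$$d\eta/ds=O(\ell^3)\,\eta. \tag{6}$$
The coefficient is integrable. So the propagator for corrected vectors is bounded up to both ends of an arc. Within $0<|h|\le\delta$ it is $\mathrm{Id}+O(\sqrt\delta)$.

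Let $w(s;z_*)$ be the arc on sheet $\nu=\nu_k$ leaving $(0,z_*)$. For $\zeta\in\mathbb R^d$, put $V(s)=\partial_{z_*}w(s;z_k)\zeta$. By (5), $V^h=O(|h|\ell)$ and $V^z\to\zeta$ as $s\to0$.

At the other end, write $w(s;z_*)=\tilde w(s-\Phi_k(z_*);z'(z_*))$, where $\tilde w(\cdot\,;z')$ arrives at $(0,z')$ at time $0$. Differentiating, we obtain
$$\eta\to(0,\zeta)\ \text{ at the start},\qquad\eta^h\to\Theta_\nu(z_{k+1})\,\nabla\Phi_k(z_k)\cdot\zeta\ \text{ at the end}. \tag{7}$$
In the same way, on the first arc the variation with respect to $u$ ends with
$$\eta^h\to c_1:=\Theta_{\nu_0}(z_1)\,\frac d{du}\Phi_0(X(u))\Big|_{u=0}. \tag{8}$$

### 3.2 The true orbit

Fix a transversal trajectory $W$ and a constant $A_0$ much larger than $1$ and all $|\Theta_i(z_k)|$. The *collar* at a crossing endpoint of an arc is the nearby part of its sheet on which $A_0\varepsilon\le|h|\le\delta$. Along true orbits, tangent vectors are transported by the derivative of the turn map.

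**Lemma 2.** *Let $1\le k<N$ and $\nu=\nu_k$. Consider true orbits starting on $\Sigma_\nu$, on sheet $\nu$, at slow time $\tau_k+o(1)$, with $z=z_k+o(1)$ and $A_0\varepsilon\le|h|=O(\varepsilon)$. The following hold uniformly.*

(i) *$W_\varepsilon=W+o(1)$ until the orbit has passed through the collar at $z_{k+1}$.*

(ii) *Suppose the initial corrected vector is $(0,\zeta)+o(1)$. At every turn in the final collar with $h=O(\varepsilon)$, the corrected vector is bounded and*
$$\eta^h=\Theta_\nu(z_{k+1})\,\nabla\Phi_k(z_k)\cdot\zeta+o(1).$$

*On the first arc, the same holds for the orbits of $X(u)$, $u\in I_\varepsilon$, and the vector $\partial_u$, with $\eta^h=c_1+o(1)$. On the last arc, (i) holds up to time $R$.*

*Proof.* By Lemma 1, a turn $w\mapsto w'$ in a collar satisfies
$$h'=h-\varepsilon\Theta_\nu(z)+O(\varepsilon|h|\ell^2),\qquad z'=z+O(\varepsilon\ell),$$
$$Dw'=\mathrm{Id}-\frac{m_\nu\varepsilon}hB(z)+O_{\mathcal N}(\varepsilon^2/h^2)+O(\varepsilon\ell^2).$$
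Expanding $\ln|h'|$ gives
$$K_\nu(w')=K_\nu(w)+\frac{m_\nu\varepsilon}hB(z)+O_{\mathcal N}(\varepsilon^2/h^2)+O(\varepsilon\ell^2).$$
Since products in $\mathcal N$ vanish,
$$K_\nu(w')\,Dw'\,K_\nu(w)^{-1}=\mathrm{Id}+O_{\mathcal N}(\varepsilon^2/h^2)+O(\varepsilon\ell^4).$$

For small $\delta$, $h$ moves monotonically through the collar, by an amount comparable to $\varepsilon$ per turn. Summing over the turns,
$$\sum\varepsilon\ell^4=O(\sqrt\delta),\qquad\sum\varepsilon^2/h^2=O(1).$$
So $z$ and the slow time change by $O(\sqrt\delta)$. In particular, $z$ stays where these estimates apply. The corrected derivative across any part of the collar is
$$\mathrm{Id}+O_{\mathcal N}(1)+O(\sqrt\delta), \tag{9}$$
with constants independent of $\delta$.

Where $|h|\ge\delta$, the turn map is $w+\varepsilon Y_\nu(w)+O(\varepsilon^2)$ in $C^1$, and it takes time $T+O(\varepsilon)$. This is an Euler scheme. For fixed $\delta$, its iterates and their derivatives converge to the averaged flow and its derivative. By (5), an error $O(\sqrt\delta)$ in $z$ at the level $|h|=\delta$ is amplified only by a bounded factor. Letting $\varepsilon\to0$ and then $\delta\to0$ proves (i).

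For (ii), by (9) the corrected vector after the first collar is $(0,\zeta)+O(\sqrt\delta)+o(1)$. By (6), it agrees to this accuracy with the averaged variation in (7). The corrected averaged propagator is bounded, so the agreement persists up to the second collar. There (9) keeps the vector bounded and changes $\eta^h$ by $O(\sqrt\delta)$. Again let $\varepsilon\to0$ and then $\delta\to0$.

For the first arc, start from a hit of $\Sigma_{\nu_0}$ that occurs within bounded time and depends smoothly on $X(u)$. Its coordinates converge in $C^1$ to the projection of $X(u)$. The argument is then the same, with (8) in place of (7). ∎

## 4. Proof of Theorem 1

### 4.1 The outcome of a crossing

Put $e=h/\varepsilon$. Suppose $z=z_*+o(1)$ and $|e|$ stays between two positive constants. By Lemma 1, any bounded number of steps then follows, up to $o(1)$, the *model walk*
$$(e,i)\mapsto(e-\Theta_j(z_*),\ j),\qquad j=i\ \text{ if }e<0,\qquad j=3-i\ \text{ if }e>0 .$$

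**Lemma 3.** *Let $\phi_\mu(z_*)<0$, put $\vartheta=|\Theta_\mu(z_*)|$, and let $A$ be a large integer. Start the walk on $\Sigma_\mu$, on sheet $\mu$, with $|e|=(A+\xi)\vartheta$ and $0<\xi<1$.*

*After at most one point is removed, $(0,1)$ splits into intervals with the following properties. On each interval the sequence of sections is constant, $e$ never vanishes, and the walk ends on a fixed sheet $\nu$ with $|e|\to\infty$. The intervals leading to $\nu$ have total length $P_\nu(z_*)$.*

*Proof.* Let $\mu=i\in\{1,2\}$ and $j=3-i$. The first positive value is $e=(1-\xi)\vartheta$, and the next step follows $l_j$. If $e<\Theta_j$, the walk enters sheet $j$ and $e\to-\infty$. If $e>\Theta_j$, then $\Theta_j<\vartheta$, so $\Theta_3<0$. The walk then stays positive and gains $|\Theta_3|$ every two steps. The first case has probability $\min(\Theta_j^+,\vartheta)/\vartheta=P_j$.

Let $\mu=3$. Until capture, the values on $\Sigma_1$ are $(n+\xi)\Theta_3$ and those on $\Sigma_2$ are $(n+\xi)\Theta_3-\Theta_2$, with $n$ an integer. One of them vanishes for at most one $\xi$. If $\Theta_1,\Theta_2>0$, the walk reaches $(\xi\Theta_3,1)$. It enters sheet $2$ if $\xi\Theta_3<\Theta_2$, and sheet $1$ otherwise. If only one $\Theta_j$, $j\in\{1,2\}$, is positive, then $e$ can become negative only on $l_j$, and $P_j=1$. ∎

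### 4.2 Induction over the crossings

Apply Lemma 3 at $z_k$, with $\mu=\nu_{k-1}$ and $(A-2)\vartheta>A_0$. Let $\Delta_k$ be a finite union of disjoint closed intervals, each inside an interval leading to $\nu_k$. Its length can be taken arbitrarily close to $P_{\nu_k}(z_k)$.

Define $c_1$ by (8), and for $1\le k<N$ put
$$c_{k+1}=c_k\,(\kappa_{\nu_k}-\kappa_{\nu_{k-1}})(z_k)\ \Theta_{\nu_k}(z_{k+1})\ \nabla\Phi_k(z_k)\cdot b(z_k).$$
Two of the numbers $1/\Theta_1$, $1/\Theta_2$, $2/(\Theta_1+\Theta_2)$ can coincide only if $\Theta_1=\Theta_2$. So (2) gives $c_k\neq0$ for all $k\le N$.

Let $w_n$ denote the successive turns along the arc before crossing $k$, and $h_n$ their energies. Let $n=n(u)$ be the first index with
$$|h_{n+1}|<A\vartheta\varepsilon\le|h_n|.$$
We prove the following statement for $k=1,\dots,N$.

**(H$_k$)** There are disjoint intervals $I\subset I_\varepsilon$ of total length at least $\big(\prod_{j<k}|\Delta_j|-o(1)\big)|I_\varepsilon|$ such that, uniformly:

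1. $|I|L^{k-1}/\varepsilon\to\infty$.
2. For $u\in I$, $W_\varepsilon=W+o(1)$ up to turn $n(u)+1$. The first turn on this arc is a $C^1$ function of $u\in I$.
3. At turns $n(u)$ and $n(u)+1$, the corrected vector of $\partial_uw$ satisfies $|\eta|=O(L^{k-1})$ and $\eta^h=L^{k-1}(c_k+o(1))$.

Lemma 2 gives (H$_1$) with $I=I_\varepsilon$. Assume (H$_k$), and fix one of its intervals $I$.

**Equidistribution.** Define $\xi(u)\in[0,1)$ and $\psi(u)$ by
$$(1-\xi)|h_n|+\xi|h_{n+1}|=A\vartheta\varepsilon,\qquad\psi=n+\xi .$$
The index $n(u)$ changes only where $|h_n|=A\vartheta\varepsilon$. These points are isolated by property 3, and the two formulas for $\psi$ agree there. So $\psi$ is continuous and piecewise $C^1$.

We have $|h_n|-|h_{n+1}|=\varepsilon(\vartheta+o(1))$. The definition of $\xi$ and its derivative therefore give
$$\frac{|h_n|}\varepsilon=(A+\xi)\vartheta+o(1),\qquad\psi'=\pm\frac{L^{k-1}(c_k+o(1))}{\varepsilon\vartheta}, \tag{10}$$
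where $\pm$ is the sign of $h$ on the sheet.

Thus $\psi'$ is constant up to a factor $1+o(1)$, and $|\psi(I)|\to\infty$ by property 1. Consider the components $I'$ of $\psi^{-1}(\Delta_k+\mathbb Z)$, discarding any that touch an end of $I$. They fill a proportion $|\Delta_k|-o(1)$ of $I$. Each has length comparable to $\varepsilon L^{1-k}$, so $|I'|L^k/\varepsilon\to\infty$.

**The shear.** On each $I'$, the index $n$ is constant and $\xi$ stays in one component of $\Delta_k$. By (10) and Lemma 3, all orbits from $I'$ make the same bounded sequence of steps, with $|h|$ comparable to $\varepsilon$. They reach a point $w_{\rm out}\in\Sigma_{\nu_k}$ on sheet $\nu_k$ with $A_0\varepsilon\le|h|=O(\varepsilon)$. This point is $C^1$ in $u$. Meanwhile $z$ and the slow time change by $O(\varepsilon L)$.

By Lemma 1, the derivative of this passage is $\mathrm{Id}+O_{\mathcal N}(1)+O(\varepsilon L^2)$. At both of its ends, $\ln|h|=-L+O(1)$. So on corrected vectors it acts as
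$$K_{\nu_k}(w_{\rm out})\big(\mathrm{Id}+O_{\mathcal N}(1)+O(\varepsilon L^2)\big)K_{\nu_{k-1}}(w_n)^{-1}=L\,(\kappa_{\nu_k}-\kappa_{\nu_{k-1}})(z_k)\,B(z_k)+o(L).$$
By property 3, the outgoing corrected vector is
$$L^k\Big[\big(0,\ c_k(\kappa_{\nu_k}-\kappa_{\nu_{k-1}})(z_k)\,b(z_k)\big)+o(1)\Big].$$
If $k<N$, Lemma 2 now gives (H$_{k+1}$) for the intervals $I'$. If $k=N$, it shows that these orbits follow $W$ up to time $R$.

### 4.3 Conclusion

Letting $|\Delta_k|\to P_{\nu_k}(z_k)$ gives the lower bound in (a).

For the upper bound, consider the trajectories that follow $W$ up to a crossing $k$, take another sheet $\nu$ with $P_\nu(z_k)>0$, and stop shortly afterwards. They are nondegenerate, so the lower bound applies to each of them. For small $r$, their events and the event for $W$ are pairwise disjoint. The lower bounds sum to $1$, so each is a limit. This proves (a).

For (b), Fubini's theorem gives a direction $\mathbf e$ in $\Pi$ such that $\partial_{\mathbf e}\Phi_0(X)\ne0$ almost surely on the event that there is a crossing. Let $u$ be independent of $X$ and uniform on $[0,\sqrt\varepsilon]$. The law of $X+u\mathbf e$ converges to that of $X$ in total variation.

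Given $X$, the limit process has countably many trajectories. By (a), the path from $X+u\mathbf e$ converges to it in law. If there is no crossing, this is classical averaging. Integrating over $X$ proves (b). ∎

## 5. Proof of Theorem 2

### 5.1 Generic perturbations

By §3.1, preimages of null sets under $W(0)\mapsto z_k$ are null. There are countably many sequences of sheets. So it suffices to show that, generically, $\Theta_1-\Theta_2$ and $v\cdot\nabla\Phi$ have null zero sets. Here $\Phi(z)$ is the $s$-length of the transversal arc leaving $z$ on a given sheet $\nu$; it is defined on an open set.

Fix a closed ball $Q$ with rational centre and radius, and an integer $n\ge1$. We use two elementary facts.

- For continuous functions on $Q$, having a zero set of measure less than $1/n$ is an open condition.
- For all but countably many $t$, the set $\{F+tG=0,\ G\ne0\}$ is null, because these sets are disjoint for different $t$.

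Add to $(f_1,f_2)$ a multiple of $(E_q,E_p)$, cut off near a point of $l_1(z)$. This changes $\Theta_1$ by a nowhere vanishing function and leaves $\Theta_2$ unchanged. Adding a constant to $g$ shifts $v$. Hence, generically, $\Theta_1\ne\Theta_2$ and $v\ne0$ almost everywhere.

Let $\mathcal O$ be the set of perturbations for which every $z\in Q$ starts a transversal arc on sheet $\nu$. The bounds (4) are locally uniform in the perturbation. So by (5), $\mathcal O$ is open and $\Phi\in C^1(Q)$ depends continuously on the perturbation.

Take an element of $\mathcal O$ with $v\ne0$ almost everywhere. By Fubini, there is $\gamma\in\mathbb R^d$ with $\gamma\cdot v\ne0$ almost everywhere on $Q$. The arcs from $Q$ pass through a $C^1$ flow box away from $h=0$. So there is a smooth function $\varrho(w)$, supported in this box, such that
$$\Psi(z)=\int_{\text{arc from }z}\varrho\,ds$$
is arbitrarily $C^1$-close to $\gamma\cdot z$ on $Q$. We may thus assume that the zero set of $v\cdot\nabla\Psi$ has measure less than $1/n$.

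Divide the perturbation by $1+t\varrho$ on $G_\nu$. This leaves $v$ and the averaged orbits unchanged, and it replaces $\Phi$ by $\Phi+t\Psi$. By the two facts above, the condition that the zero set of $v\cdot\nabla\Phi$ in $Q$ has measure less than $1/n$ is open and dense in $\mathcal O$. Adjoin the interior of the complement of $\mathcal O$, and intersect over $Q,\nu,n$. This proves (a).

### 5.2 Periodic double wells

Regard $\omega=1/T$ as a function of $(J,z)$.

**Lemma 4.** *Suppose $S=S_\nu$ is not constant. Each of the following functions of $J$ is analytic and is constant on no interval:*

1. *the integral $\Phi(J)=\int\omega\,dz$ over an excursion;*
2. *the integral $\Phi_0(J)$ over the part of an excursion after a fixed point $z_0$;*
3. *$\bar\omega(J)=\int_{\mathbb T}\omega\,dz$, for $0<J<\min S$ if $\nu=1,2$, and for $J>\max S$ if $\nu=3$.*

*Proof.* The Morse coordinates of the unperturbed system can be chosen analytic. The time spent in the box is $\int d\theta/\tilde\lambda$. So $T(h,\cdot)$ extends holomorphically to a neighbourhood of $\mathbb T$ that is independent of small $h$, with the bound $O(\ell)$.

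The identity $J=S+\int_0^hT\,dh$ shows that $S$ is analytic. It also shows that $Y^h_\nu=-\partial_zJ=-S'+O(|h|\ell)$ is holomorphic in $z$. Picard iteration in (5) then gives analytic dependence on $z_*$. Away from $h=0$ the averaged system is analytic. So all three functions are analytic.

Let $\nu=1$ or $2$; for $\nu=3$, reverse the signs of $J$ and $S$. Since $Y^z_\nu=T$, (4) gives $\partial_hT=-m_\nu/(\lambda h)+O(\ell)$. Put $D=S(z)-J$, so that $D\asymp|h|\ell$. For small $D$,
$$-\partial_J\omega=\frac{\partial_hT}{T^3}\asymp\frac1{D\ln^2D}. \tag{11}$$
Elsewhere $\partial_J\omega$ is locally bounded. Extended by zero, $\omega$ is absolutely continuous in $J$. So each of the three integrals has derivative $\int\partial_J\omega\,dz$ for almost every $J$.

Increase $J$ and follow the interval of integration for as long as $S>J$ inside it and its moving ends are simple roots of $S=J$. In case 2, also require $S(z_0)>J$. The integral stays analytic. At the limiting level $J_1$, one of three things happens.

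- *The interval shrinks to a point.* Then the integral is positive and tends to $0$.
- *The limiting interval has positive length, and its closure contains a critical point $c$ with $S(c)=J_1$.* Then $S(z)-J_1=O((z-c)^2)$, so (11) is not integrable at level $J_1$. By Fatou's lemma, the derivative tends to $-\infty$. This always happens in case 3.
- *In case 2, $S(z_0)=J_1$ and the limiting interval is a complete transversal arc.* The function $\Phi$ of this arc is analytic at $J_1$, while $\Phi-\Phi_0\asymp(J_1-J)/|\ln(J_1-J)|$. So $\Phi_0$ does not extend analytically to $J_1$.

In each case the function is not constant. ∎

The crossings of the limit process form a Markov chain: at $z_n$, choose $\nu_n$ with probabilities $P_\nu(z_n)$, and put $z_{n+1}=\sigma_{\nu_n}z_n$. A sheet with constant $S_\nu$ takes no part in it.

Since $S_\nu\circ\sigma_\nu=S_\nu$, the map $\sigma_\nu$ carries $\phi_\nu^+dz$ to $\phi_\nu^-dz$. Since $\sum\phi_\nu=0$, the measure
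$$\mathfrak m=\sum_\nu\phi_\nu^+\,dz=\sum_\nu\phi_\nu^-\,dz$$
is stationary. It is finite. If $S_1-S_2$ is not constant, it is equivalent to Lebesgue measure.

Almost every initial point either never reaches the separatrix or reaches it transversally. In the second case the first crossing point has an absolutely continuous law, even when the initial $z$ is fixed. The same is then true of all later crossing points.

By Lemma 4, only countably many crossing points give a non-transversal arc or violate (2). They are almost surely avoided, and almost surely no crossing occurs at time $R$. Lemma 4 also gives $\partial_J\Phi_0\ne0$ almost surely.

Finally, under $\mathfrak m$ the durations of the excursions form a stationary positive sequence. Their sum diverges almost surely, so there are finitely many crossings before time $R$. This proves (b). ∎

## 6. Proof of Theorem 3

**The limit process is ergodic.** Consider the stationary chain $(z_n,\nu_n)$. Its transition probabilities from $(z,\nu)$ depend only on $\sigma_\nu z$. Hence the indicator of an invariant set of states has the form $F(z)$, with $F\circ\sigma_\nu=F$ almost everywhere on $\{\phi_\nu>0\}$. Since $\sigma_\nu$ is an involution exchanging the signs of $\phi_\nu$, this identity holds almost everywhere. By irreducibility, $F$ is constant, so the chain is ergodic.

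Volume on $\Omega$ projects to $dJ\,dz=\phi_\nu^+(z_*)\,dz_*\,d\tau$, where $z_*$ is the start of the current excursion and $\tau$ is the time since then. So the limit process started from normalized volume is the stationary suspension of the chain, and it is ergodic. If $\bar a$ denotes the average of $a$ over periodic orbits, then
$$\mathbb E\,\Big|\frac1R\int_0^R\bar a(W)\,d\tau-\langle a\rangle\Big|\to0\qquad(R\to\infty). \tag{12}$$

**True orbits stay near $\Omega$.** We use Arnold's theorem on perpetual adiabatic invariance [17, Ch. II]. Suppose that, for an analytic periodic Hamiltonian, the level $J=J_*$ consists of regular periodic orbits for all $z$, and $\bar\omega'(J_*)\ne0$. Then for every $r>0$ and all small $\varepsilon$, every orbit that meets this level satisfies $|J-J_*|<r$ for all time.

By Lemma 4, on each sheet there are such levels outside $\overline\Omega$ and arbitrarily close to it. For small $\varepsilon$, no orbit from $\Omega$ meets them. Let $\Omega_\varepsilon$ be the union of all true orbits through $\Omega$. It is open, invariant and uniformly bounded, and
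$$\operatorname{vol}(\Omega_\varepsilon\setminus\Omega)\to0. \tag{13}$$

**From finite to infinite time.** By uniform approximation we may take $a$ smooth. Put
$$M_R=\frac\varepsilon R\int_0^{R/\varepsilon}a(X(t))\,dt-\langle a\rangle,$$
and let $\|\cdot\|$ be the norm of $L^1(\Omega_\varepsilon)$.

Adjoin a slow variable $\hat z$ with $d\hat z/dt=\varepsilon a$ and $\hat z(0)=0$. This does not affect $\Theta_\nu$, $\Phi_k$ or (2). By Theorems 1(b) and 2(b), for fixed $R_0$ the variable $M_{R_0}$ converges in law to the corresponding average for the limit process. So (12) and (13) give
$$\lim_{R_0\to\infty}\limsup_{\varepsilon\to0}\|M_{R_0}\|=0 .$$

The true flow preserves volume on $\Omega_\varepsilon$. Cutting $[0,R]$ into blocks of length $R_0$ therefore gives
$$\|M_R\|\le\|M_{R_0}\|+CR_0/R,$$
with $C$ independent of $\varepsilon$. By Birkhoff's theorem this also holds for $R=\infty$. The theorem follows. ∎

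## 7. Proof of Theorem 4

We first isolate two generic conditions. One of them forces an invariant set, or its complement, to contain an interval up to a null set. The other forces such a set to fill the circle.

### 7.1 Two generic conditions

For distinct points $z_1,\dots,z_n\in\mathbb T$, a *relation* is an equation of one of the forms
$$S_\nu(z_i)=S_\nu(z_j),\qquad S_\nu'(z_i)=0,\qquad S_\nu''(z_i)=0 .$$
We regard it as a linear equation on the 2-jets of $(S_1,S_2)$ at these points. The two conditions are:

**(G1)** For every $n$, no $n$ distinct points satisfy $n+1$ linearly independent relations.

**(G2)** $\displaystyle\Lambda:=\sum_\nu\int_{\mathbb T}\phi_\nu\ln|\phi_\nu|\,dz\neq0$.

By (G1) with $n=1$, the $S_\nu$ are Morse functions and no two have a common critical point. In particular, none of $S_1,S_2,S_3,S_1-S_2$ is constant.

A variation $\delta H$ changes the areas by
$$\delta S_i=-\oint_{l_i}\big(\delta H-\delta H(C)\big)\,dt.$$
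Bump functions near a point of each loop realize any smooth pair $(\delta S_1,\delta S_2)$. The space $\mathcal B$ is $C^\infty$-dense on compact sets, because it contains trigonometric polynomials with arbitrary periods in $p,q$. So variations in $\mathcal B$ give a $C^2$-dense space of pairs. In particular, they realize arbitrary 2-jets at finitely many points.

Fix $n+1$ independent relations and a compact set of configurations of $n$ distinct points. The set of $H$ for which no such configuration satisfies all the relations is open.

It is also dense. Through any $H$ there is a small finite-dimensional family in which the relations cut out a submanifold of codimension $n+1$ in the product of parameters and configurations. Its projection to the parameters has measure zero. A countable intersection shows that (G1) is residual.

Condition (G2) is open. If $H$ satisfies (G1), the zeros of the $\Theta_\nu$ are simple, and
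$$\delta\Lambda=\int_{\mathbb T}\Big(\delta S_1'\,\ln\Big|\frac{\Theta_1}{\Theta_3}\Big|+\delta S_2'\,\ln\Big|\frac{\Theta_2}{\Theta_3}\Big|\Big)dz .$$
The function $\ln|\Theta_1/\Theta_3|$ is integrable and unbounded, hence not constant. So $\delta\Lambda\ne0$ for some variation, and (G2) is dense.

We have already seen that a barrier prevents irreducibility. From now on assume (G1), (G2), and that there is no barrier. Let $\mathcal A\subset\mathbb T$ be measurable and invariant, and put $Z=Z_1\cup Z_2\cup Z_3$.

### 7.2 An interval

**Lemma 5.** *The indicator $1_{\mathcal A}$ is almost everywhere constant on some interval.*

*Proof.* Take the two-sided stationary chain $(z_n,\nu_n)$. Since $|\sigma_\nu'(z)|=|\phi_\nu(z)|/|\phi_\nu(\sigma_\nu z)|$,
$$\mathbb E\ln|\sigma_{\nu_0}'(z_0)|=\Lambda/\mathfrak m(\mathbb T)\neq0 .$$
Reversing time if necessary, assume this mean is negative. Put $F_n=\sigma_{\nu_{n-1}}\circ\dots\circ\sigma_{\nu_0}$ and $d(z)=\operatorname{dist}(z,Z)$. By the ergodic theorem and the Borel–Cantelli lemma, with positive probability there are constants $c,C>0$ such that
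$$|F_n'(z_0)|\le Ce^{-cn},\qquad d(z_n)\ge c(n+1)^{-2}\qquad(n\ge0).$$

Because $S_\nu$ is Morse, both $|S_\nu'(z)|$ and $|S_\nu'(\sigma_\nu z)|$ are at least a constant times $d(z)$. Therefore $(\ln|\sigma_\nu'|)'=O(d^{-2})$.

Let $I$ be a sufficiently short interval around $z_0$. We claim that every $F_n$ is defined on $I$, with distortion at most $2$. If this holds up to $n$, then $|F_jI|\le2C|I|e^{-cj}<d(z_j)/2$ for $j\le n$. So $F_{n+1}$ is defined on $I$. The logarithm of its distortion is $O\big(|I|\sum_je^{-cj}(j+1)^4\big)$, which is less than $\ln2$. This proves the claim.

Let $\epsilon_n(z)$ be the supremum, over intervals of length at most $1/n$ containing $z$, of the proportion on which $1_{\mathcal A}\neq1_{\mathcal A}(z)$. By Lebesgue's density theorem, $\epsilon_n\to0$ almost everywhere. All $z_n$ have the same absolutely continuous law. So $\epsilon_n(z_n)\to0$ in probability, and hence almost surely along a subsequence.

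Apply this to the intervals $F_nI$, and pull back using invariance and bounded distortion. We get $1_{\mathcal A}=1_{\mathcal A}(z_0)$ almost everywhere on $I$. ∎

### 7.3 The orbit graph

Let $\mathcal G$ be the graph with vertex set $\mathbb T$ and an edge $\{z,\sigma_\nu z\}$ of colour $\nu$ for each $z\notin Z_\nu$. Multiple edges are allowed. There are no loops, because $S_\nu'$ has opposite signs at the two ends of an edge.

**Lemma 6.** *The graph $\mathcal G$ has no finite component. Each of its finite subgraphs has at most as many edges as vertices.*

*Proof.* Take a finite connected subgraph with $n$ vertices and $e$ edges. Each edge gives a relation $S_\nu(z)=S_\nu(z')$.

Consider a linear dependence among these relations, giving absent edges the coefficient zero. Any two of the functionals $S_1(z),S_2(z),S_3(z)$ are independent. So at each vertex the three coefficients are either all zero or all nonzero. By connectedness, the relations are independent unless every vertex has degree $3$. In that case their rank is at least $e-1$.

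If some vertex has degree less than $3$, (G1) gives $e\le n$. Otherwise (G1) gives $3n/2-1\le n$, so $n=2$ and the subgraph is a barrier. This is excluded, and the second assertion follows.

Now suppose $F$ is a finite component, with $n$ vertices. We have just seen that some vertex has degree less than $3$. So $\beta_\nu:=|F\cap Z_\nu|$ is positive for some colour.

For a colour $\nu$, choose one critical point of $S_\nu$ for each critical value that $S_\nu$ takes on $F$. Call the resulting set $C_\nu$. Consider these relations:

- those given by the $(n-\beta_\nu)/2$ edges of colour $\nu$;
- $S_\nu(z)=S_\nu(c)$ for each $z\in(F\cap Z_\nu)\setminus C_\nu$, with the corresponding $c\in C_\nu$;
- $S_\nu'(c)=0$ for each $c\in C_\nu$.

They are independent, because the relations between values form a forest. Their number is $(n+\beta_\nu)/2+|C_\nu\setminus F|$.

The relations of two different colours are jointly independent. Choose two colours $\nu,\nu'$ with $\beta_\nu>0$. We obtain more than $n+|C_\nu\setminus F|+|C_{\nu'}\setminus F|$ independent relations among at most that many points. This contradicts (G1). ∎

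### 7.4 From an interval to the circle

By Lemma 5, after replacing $\mathcal A$ by its complement if necessary, the open set
$$U=\{z:\ \mathcal A\text{ has full measure in a neighbourhood of }z\}$$
is nonempty. Each $\sigma_\nu$ preserves $U\setminus Z_\nu$. It remains to prove that $U=\mathbb T$.

Suppose first that $U$ has infinitely many components. Call a component *regular* if its closure misses $Z$. All but finitely many are regular. If $I$ is regular, then $\sigma_\nu I$ is another component of $U$.

Let $\Gamma$ be the graph whose vertices are the regular components, with an edge of colour $\nu$ between $I$ and $\sigma_\nu I$ when both are regular. All but finitely many vertices of $\Gamma$ have degree $3$.

Every finite subgraph of $\Gamma$ has at most as many edges as vertices. To see this, form its double cover, whose vertices are pairs (component, endpoint). This cover maps to $\mathcal G$, preserving colours. By Lemma 6, the image can be oriented with all out-degrees at most $1$. Pulling back this orientation gives the inequality for the cover, and hence for the subgraph.

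It follows that each component of $\Gamma$ has at most one cycle, and that each finite component contains a vertex of degree less than $3$. So there are only finitely many finite components, and some component is infinite.

From an infinite component, remove a finite connected subgraph that contains its cycle, if any, and all its vertices of degree less than $3$. Any edge leaving this subgraph leads into a full infinite binary tree.

For a regular component $I$, define the fluxes $Q_\nu(I)=\int_I\phi_\nu\,dz$. They satisfy
$$Q_\nu(I)\ne0,\qquad\sum_\nu Q_\nu(I)=0,\qquad Q_\nu(\sigma_\nu I)=-Q_\nu(I),\qquad\sum_{I,\nu}|Q_\nu(I)|<\infty .$$
By the two middle identities, the total flux through every generation of the tree equals the nonzero flux through its root edge. This contradicts the last inequality.

So $U$ has finitely many components, and $\partial U$ is finite. Each $\sigma_\nu$ preserves $\partial U\setminus Z_\nu$, so $\partial U$ is a union of finite components of $\mathcal G$. By Lemma 6 it is empty. Hence $U=\mathbb T$, the set $\mathcal A$ has full measure, and $H$ is irreducible.

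Finally, a barrier is a double point of the curve $(S_1,S_2)$, so a simple closed curve has none. ∎
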